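\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\Q}{\mathbb Q}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\hH}{\widehat H}\newcommand{\e}{\mathrm e}
\newcommand{\tn}[1]{\|#1\|_{\T}}

\begin{document}

\title[Absolutely continuous spectrum for every frequency]{Absolutely continuous spectrum of multidimensional quasiperiodic Schr\"odinger operators for every frequency vector}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the operator $\Delta+v(\theta+\la n,\alpha\ra)$ on $\ell^2(\Z^d)$ has absolutely continuous spectrum for every frequency vector $\alpha\in\R^d$ and every phase, provided $v$ is small in a finite smoothness norm. The smallness depends only on $d$. This extends to all dimensions a theorem of Avila--Fayad--Krikorian and Hou--You. The corresponding statement for multifrequency operators on $\ell^2(\Z)$ is false, by a counterexample of Avila and Jitomirskaya.
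\end{abstract}

\maketitle

\section{Introduction and main results}

We study the quasiperiodic Schr\"odinger operators on $\ell^2(\Z^d)$ given by
\begin{equation}\label{op}
(H_{v,\alpha,\theta}u)_n=\sum_{|n'-n|=1}u_{n'}+v(\theta+\la n,\alpha\ra)u_n .
\end{equation}
Here $v$ is a real function on $\T=\R/\Z$, $\theta\in\T$ is the \emph{phase}, and $\alpha\in\R^d$ is the \emph{frequency}. Let $\mu_{v,\alpha,\theta}$ be the spectral measure of $\delta_0$. We ask whether a small potential always leaves some absolutely continuous (ac) spectrum, whatever the arithmetic of $\alpha$.

For $d=1$ and analytic $v$ the answer is yes. Diophantine frequencies were treated by Dinaburg--Sinai \cite{DS} and Eliasson \cite{E}, and by Bourgain--Jitomirskaya \cite{BJ} with a smallness condition independent of $\alpha$. Avila--Fayad--Krikorian \cite{AFK} and Hou--You \cite{HY} removed every arithmetic condition, and Avila \cite{A1,A2} showed that the spectrum is then purely ac. See \cite{FK} for smooth potentials. These works rely on two-by-two cocycles.

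\subsection{Multifrequency Schr\"odinger operators}
A vector of frequencies can enter in two ways. The first is to keep the lattice $\Z$ and take a potential $v(\phi+n\alpha)$ with $v$ defined on $\T^d$. Hou, Wang and Zhou \cite{HWZ} obtained ac spectrum in this model for several classes of Liouvillean vectors. Some restriction on $\alpha$ is necessary there: they report a counterexample of Avila and Jitomirskaya, namely a vector $\alpha\in\T^2$ for which typical analytic potentials have no ac spectrum.

The second way is \eqref{op} with $d\ge2$, where transfer matrices are not available. In higher dimension, ac spectrum has been derived from localization for the Aubry dual, see Bourgain \cite{B} and Shi \cite{S}. In the continuum it has been obtained by constructing Bloch waves, see \cite{KS,KPS}. To our knowledge, the known results for \eqref{op} with rationally independent $\alpha$ all assume a Diophantine condition or discard a set of frequencies. The route through localization cannot reach every $\alpha$, because the dual operator may have no eigenvalues at all \cite{G}. We show that no condition is needed.

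\begin{Theorem}\label{main}
For every $d\ge1$ there are $\ell\in\mathbb N$ and $\varepsilon_0>0$ with the following property. If $\|v\|_{C^{\ell+1}}<\varepsilon_0$, then for every $\alpha\in\R^d$ and every $\theta\in\T$, the ac spectrum of $H_{v,\alpha,\theta}$ has positive Lebesgue measure.
\end{Theorem}

Smallness cannot be dropped, since large analytic potentials give localization \cite{CSZ}. Theorem \ref{main} follows from a quantitative statement. Let $f_0$ be the density of the spectral measure for $v=0$.

\begin{Theorem}\label{quant}
There is $E_*=E_*(d)>0$ such that for every compact interval $I\subset(2d-E_*,2d)$ and every $\eta>0$ there is $\varepsilon>0$ with the following property. If $\|v\|_{C^{\ell+1}}<\varepsilon$, then for all $\alpha$ and $\theta$ there is a function $f\ge0$ with
\[
d\mu_{v,\alpha,\theta}\ge f\,dE,\qquad \int_I|f-f_0|\,dE\le\eta .
\]
\end{Theorem}

Thus the ac spectrum fills almost all of $I$ as $v\to0$, and the singular mass of $I$ tends to zero, uniformly in $\alpha$ and $\theta$. We do not prove that the spectrum is purely ac, nor do we treat energies far from the edges. The exponent $\ell$ is very large.

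Duality gives a consequence for the first model at large coupling.

\begin{Corollary}\label{cor}
Let $I$, $\eta$ be as above, and let $\lambda$ be large, depending only on $d,I,\eta$. For every rationally independent $\alpha\in\T^d$, the spectrum of $\Delta+2\lambda\sum_{j=1}^d\cos2\pi(x_j+n\alpha_j)$ on $\ell^2(\Z)$ covers $\lambda I$ up to measure $\eta\lambda$, and its density of states has a nonzero ac part.
\end{Corollary}

\subsection{Method of proof}
We construct approximate Bloch waves of almost constant modulus for most quasimomenta $x$. They need not converge. Since $\alpha$ is fixed, resonances have to be removed by moving $x$. We move it in a direction in which the wave at $x$ is faster than every other state of the same energy. This inequality propagates through all scales, and it yields a Wegner estimate. Decay comes from recurrence alone. At scales where $\alpha$ is extremely close to a rational vector, we use a WKB construction.

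The use of positive commutators, the eigenvalue count and the multiscale decay argument descend from \cite{M}, \cite{W} and \cite{FS}. The semiclassical treatment of nearly rational frequencies is in the spirit of \cite{HS}. The idea of leaving a large resonant phase untouched, instead of trying to make it small, comes from \cite{FK,AFK,HY,HWZ}.

\section{Preliminaries}

\subsection{Notations}
Write $\e(t)=e^{2\pi it}$, and let $\tn y$ be the distance from $y\in\R^d$ to $\Z^d$. We identify $\varphi\in L^2(\T)$ with its Fourier coefficients $\hat\varphi\in\ell^2(\Z)$. \emph{Supports and cutoffs $1_J$, $J\subset\Z$, always refer to the coefficients.} Let $S^k$ be multiplication by $\e(k\theta)$. Scalar products are antilinear in the first argument. If each $g_k$ is supported in $k+[-L,L]$, then
\begin{equation}\label{schur}
\Big\|\sum_k c_kg_k\Big\|\le\sqrt{2L+1}\,\|c\|_{\ell^2}\sup_k\|g_k\| .
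\end{equation}

\subsection{Aubry duality}
Write $H_{v,\alpha,\theta}=2d-8\pi^2\widetilde H_\theta$, and put
\[
w=-\frac v{8\pi^2},\qquad D(x)=\frac1{4\pi^2}\sum_{j=1}^d(1-\cos2\pi x_j)=\frac{|x|^2}2+O(|x|^4).
\]
Let $W$ be multiplication by $w$. The dual operator is $\hH(x)=\mathrm{diag}\,D(x+k\alpha)+W$, that is,
\begin{equation}\label{dual}
\hH(x)\varphi=\Big(w+\frac d{4\pi^2}\Big)\varphi-\frac1{8\pi^2}\sum_{j,\pm}\e(\pm x_j)\varphi(\cdot\pm\alpha_j).
\end{equation}
It is entire in $x$, $\hH(z)^*=\hH(\bar z)$, and
\begin{equation}\label{cov}
\hH(x)S^k=S^k\hH(x+k\alpha).
\end{equation}
As in \cite{GJLS}, the map $\Phi\mapsto\int_{\T^d}\e(\la x,n\ra)\Phi(x,\theta+\la n,\alpha\ra)\,dx$ is unitary from $L^2(\T^d\times\T)$ to $L^2(\T\times\Z^d)$, and it intertwines $\hH$ with $\widetilde H$. It sends $\Phi(x,\cdot)=g$ to $g(\theta)\delta_0$. Hence, for continuous $F$,
\begin{equation}\label{aubry}
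\int_\T|g(\theta)|^2\la\delta_0,F(\widetilde H_\theta)\delta_0\ra\,d\theta=\int_{\T^d}\la g,F(\hH(x))g\ra\,dx .
\end{equation}

We use the norm $|w|_\ell=\sum(1+|k|)^\ell|\hat w(k)|\le C\|w\|_{C^{\ell+1}}$, which is always assumed small. \emph{Truncating $W$ at range $L$} means discarding the $\hat w(k)$ with $|k|>L$. This changes $W$ by at most $L^{-\ell}$, as an operator on $\ell^2$ and on $\ell^1$.

\subsection{The fastest direction}
For a real function $E$ close to $D$, put
\[
\xi(x)=(\mathrm{Hess}\,E(x))^{-1}\nabla E(x).
\]

\begin{Lemma}\label{convex}
There is $\eta_0=\eta_0(d)>0$ with the following property. Let $E$ be $\eta_0$-close to $D$ in $C^3$ on a ball contained in $\{|x|<2\eta_0\}$. Fix $x$ in this ball, and let $G=\partial_{\xi(x)}E-E$. Then $G(x+y)-G(x)\le-|y|^2/4$ whenever $x+y$ lies in the ball. If $E=D$, then $G(x+y)-G(x)\le-c\tn y^2$ for all $y\in\R^d$.
\end{Lemma}

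\begin{proof}
We have $\nabla G(x)=0$ by the choice of $\xi$, and $|\xi|=O(\eta_0)$. So $\mathrm{Hess}\,G=-\mathrm{Hess}\,E+O(\eta_0)\le-\frac12$, which proves the first claim. For $E=D$ the same argument works for $|y|\le\frac1{100}$. For $\tn y\ge\frac1{100}$ we have $G(x+y)-G(x)=-D(x+y)+O(\eta_0)\le-c$.
\end{proof}

\section{Proof of main results}

The main work is the following construction.

\begin{Theorem}\label{tech}
Let $\mathcal X\subset\{0<|x|<\eta_0\}$ be compact and let $\eta>0$. If $|w|_\ell$ is small, depending only on $d,\mathcal X,\eta$, the following holds for every $\alpha\notin\Q^d$. There are a measurable set $\mathcal G\subset\mathcal X$ with $|\mathcal X\setminus\mathcal G|<\eta$, a function $\widetilde E$ with $\|\widetilde E-D\|_{C^1}<\eta$, and numbers $N_n\to\infty$. There are also real numbers $E_n(x)$ and unit vectors $\psi_n(x)$ supported in $[-N_n,N_n]$, depending measurably on $x\in\mathcal G$, such that:
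\begin{enumerate}
\item[(i)] $E_n\to\widetilde E$ uniformly on $\mathcal G$;
\item[(ii)] $\|(\hH(x)-E_n(x))\psi_n(x)\|\le N_n^{-10}$;
\item[(iii)] $|\psi_n(x)(\theta)|^2\ge1-\eta$ for all $\theta$;
\item[(iv)] $|\la\psi_n(x),S^k\psi_n(x+k\alpha)\ra|\le N_n^{-10}$ if $k\ne0$ and $x,x+k\alpha\in\mathcal G$ modulo $\Z^d$.
\end{enumerate}
\end{Theorem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{quant}]
We work with $\widetilde H_\theta$, and write $\tilde I$ for the interval corresponding to $I$. For $E_*$ small, $D^{-1}(\tilde I)\subset\T^d$ lies in $\{0<|x|<\eta_0\}$. Let $\mathcal X$ be a neighbourhood of it in this set which is a finite union of closed boxes.

Assume first that $\alpha\notin\Q^d$. Fix $x\in\T^d$. Let $\Psi$ be the operator whose columns are $S^k\psi_n(x+k\alpha)$, for those $k$ with $x+k\alpha\in\mathcal G$. Let $\Lambda=\mathrm{diag}\,E_n(x+k\alpha)$. By (ii), (iv), \eqref{cov}, \eqref{schur} and truncation at range $N_n$,
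\[
\Psi^*\Psi=I+o(1),\qquad\hH(x)\Psi=\Psi\Lambda+o(1)
\]
in norm, uniformly in $x$. Let $F\ge0$ be continuous. Approximating $\sqrt F$ by polynomials, we get
\[
\la g,F(\hH(x))g\ra\ge\|\sqrt F(\Lambda)\Psi^*g\|^2-o(1).
\]
Integrate over $x$, and substitute $x+k\alpha\mapsto x$ in the $k$-th term. By Parseval's identity, the main term becomes
\[
\int_{\mathcal G}F(E_n(x))\sum_k|\la S^k\psi_n(x),g\ra|^2dx=\int_{\mathcal G}F(E_n(x))\int_\T|\psi_n(x)|^2|g|^2\,d\theta\,dx .
\]
Now let $n\to\infty$ and use (i), (iii) and \eqref{aubry}. Since $g$ is arbitrary,
\[
\la\delta_0,F(\widetilde H_\theta)\delta_0\ra\ge(1-\eta)\int_{\mathcal G}F(\widetilde E(x))\,dx
\]
for almost every $\theta$. The left side is continuous in $\theta$, so this holds for every $\theta$.

Cut $\mathcal X$ into boxes on each of which some partial derivative of $D$ stays away from zero, and change variables along that coordinate. This shows that the image of Lebesgue measure on $\mathcal G$ under $\widetilde E$ has a density bounded by a constant $C(I)$. It also shows that, as $\eta\to0$, this density tends in $L^1(\tilde I)$ to the density of the image of Lebesgue measure under $D$. The latter is the free spectral measure. After renaming $\eta$, Theorem \ref{quant} follows for $\alpha\notin\Q^d$, with $f\le C(I)$.

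Finally, $\mu_{v,\alpha,\theta}$ is weakly continuous in $\alpha$, and the conclusion passes to weak-$*$ limits of the functions $f$. This covers $\alpha\in\Q^d$. Theorem \ref{main} follows by fixing $I$ and taking $\eta<\int_If_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $v=2\lambda^{-1}\cos2\pi\theta$. Then $2d-8\pi^2\hH(x)$ is $\lambda^{-1}$ times the operator in the statement. By \eqref{aubry} with $g=1$, its density of states is $\int\mu_{v,\alpha,\theta}\,d\theta$. Apply Theorem \ref{quant}, and note that $\min_If_0>0$.
\end{proof}

\section{Proof of Theorem \ref{tech}}

Fix
\[
\tau=\frac1{10d},\qquad a=10^5,\qquad B=10^5d .
\]
Let $M$ be a large integer depending only on $d$, specified in Section \ref{iter}, and let $\ell=20dM$. Constants $C,c$ depend only on $d$ and $\mathcal X$. All scales satisfy $N\ge N_0$, where $N_0$ is large in terms of $d,\mathcal X,\eta$.

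\subsection{Charts}
Suppose that a real function $E$ and a vector function $\psi$ are defined on the ball of radius $r$ about a real point $x$. If $\tn{k\alpha}\le r$, let $y_k$ be the shortest representative of $k\alpha$ modulo $\Z^d$. We call
\[
\psi_k=S^k\psi(x+y_k)
\]
a \emph{copy}. If $\psi(z)$ is an approximate eigenvector of $\hH(z)$ with eigenvalue $E(z)$, then by \eqref{cov} $\psi_k$ is one of $\hH(x)$, with eigenvalue $E(x+y_k)$. Put
\[
A=\hH(x)-E(x),\qquad\dot A=\partial_{\xi(x)}(\hH-E)(x),\qquad p_{r}(\varphi)=\sum_{\tn{k\alpha}\le r}\frac{|\la\psi_k,\varphi\ra|^2}{\|\psi_k\|^2}.
\]
We say that $\mathbf M(r,\kappa)$ holds at $x$ if
\[
\|\varphi\|=1,\quad p_r(\varphi)=0,\quad\|A\varphi\|\le\kappa\qquad\Longrightarrow\qquad\la\varphi,\dot A\varphi\ra\le-\kappa .
\]

\begin{Definition}
Let $R=N^{-\tau}$. Let $Q$ be a half-open dyadic cube near $\mathcal X$, with centre $x_Q$ and diameter in $(R/200,R/100]$. An \emph{$N$-chart} on $Q$ is a pair of holomorphic maps $E,\psi$ on $\mathfrak B=\{z\in\C^d:|z-x_Q|<R\}$, with $E$ real at real points, such that:
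\begin{enumerate}
\item[(C1)] $\psi$ is supported in $[-m,m]$ for some $m\le N^\tau$, and $\tn{k\alpha}>R$ for $0<|k|\le4m$.
\item[(C2)] On $\mathfrak B$ we have $|E|\le1$, $\|\psi\|\le2$ and $\|(\hH-E)\psi\|\le N^{-a}$.
\item[(C3)] At real points, the derivatives of $E-D$ of order at most $3$, and the function $|\psi(x)(\theta)|-1$, are bounded in modulus by $2/N_0-2/N$. The loop $\theta\mapsto\psi(x)(\theta)$ has winding number zero.
\item[(C4)] There is an integer $c_0$, $|c_0|\le N^\tau$, such that for $z\in\mathfrak B$, $|\lambda-E(x_Q)|\le R$ and all $\varphi$,
\[
\|[W,1_{\ge c_0}]\varphi\|\le N\|1_{[-N^\tau,N^\tau]}(\hH(z)-\lambda)\varphi\|+N^{-a}\|\varphi\| .
\]
\item[(C5)] $\mathbf M(R/10,1/N)$ holds at every $x\in Q$.
\end{enumerate}
\end{Definition}

By Cauchy's estimates, $|\nabla E|$ and $\|\nabla\psi\|$ are at most $N$ on the ball of radius $R/2$. There the gradient of $(\hH-E)\psi$ is at most $N^{1-a}$. By (C1), distinct copies with $\tn{k\alpha}\le R/10$ have disjoint supports.

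If $W$ is truncated at range $N^\tau$, then (C4) holds with its last term replaced by
\begin{equation}\label{local}
2N^{-a}\|1_{[-2N^\tau,2N^\tau]}\varphi\|,
\end{equation}
because the other two terms only involve coefficients of $\varphi$ in this interval.

To start, let $|w|_\ell\le N_0^{-a}/2$. Then $E=D$, $\psi=1$, $m=0$ is an $N_0$-chart on every cube of the right size that meets $\mathcal X$. Indeed, (C1)--(C4) are immediate. If $\|\varphi\|=1$ and $p_{R/10}(\varphi)=0$, the last claim of Lemma \ref{convex} gives $\la\varphi,(\dot A-A)\varphi\ra\le-cR^2+\|W\|$. This proves (C5).

\subsection{Small divisor lemmas}
The first lemma shrinks the set of copies that have to be excluded.

\begin{Lemma}\label{refine}
Let $K$ be large, $r_1\le1/K\le r$ and $K^{3-\ell}\le\epsilon\le r_1^2K^{-4}$. On the real ball of radius $r$ about $x$, assume that $E$ is as in Lemma \ref{convex} and $\psi$ is supported in $[-K,K]$. Assume there that $\frac12\le\|\psi\|\le2$, that $\|\nabla\psi\|\le K$, and that $(\hH-E)\psi$ and its gradient have norm at most $\epsilon$. Assume also that $|\la\psi_k,\psi_{k'}\ra|\le\epsilon$ for distinct copies, and that $\mathbf M(r,1/K)$ holds at $x$. Then
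\[
\|\varphi\|=1,\quad p_{r_1}(\varphi)\le\tfrac12,\quad\|A\varphi\|\le r_1^2K^{-3}\qquad\Longrightarrow\qquad\la\varphi,\dot A\varphi\ra\le-r_1^2/10 .
\]
\end{Lemma}

\begin{proof}
Let $\Psi$ have columns $\psi_k/\|\psi_k\|$, and let $\dot\Psi$ have columns $S^k\partial_\xi\psi(x+y_k)/\|\psi_k\|$. Let $\Lambda$ and $\dot\Lambda$ be diagonal, with entries
\[
\lambda_k=E(x+y_k)-E(x),\qquad\dot\lambda_k=\partial_\xi E(x+y_k)-\partial_\xi E(x).
\]
By \eqref{schur} and truncation at range $K$, we have $\|\dot\Psi\|\le CK^2$ and, up to errors $O(K\epsilon)$ in norm,
\begin{equation}\label{three}
\Psi^*\Psi=I,\qquad A\Psi=\Psi\Lambda,\qquad\dot A\Psi+A\dot\Psi=\dot\Psi\Lambda+\Psi\dot\Lambda .
\end{equation}
Write $\varphi=\Psi c+\varphi^\perp$ with $\Psi^*\varphi^\perp=0$. Up to $O(K\epsilon)$,
\[
c=\Psi^*\varphi,\qquad\|c\|^2+\|\varphi^\perp\|^2=1,\qquad\Lambda c=\Psi^*A\varphi .
\]
Hence $\Lambda c$, $A\Psi c$ and $A\varphi^\perp$ are $O(\beta)$, where $\beta=\|A\varphi\|+K\epsilon$. Apply the third identity in \eqref{three} to $c$, and pair it with $\Psi c$ and with $\varphi^\perp$. This gives
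\[
\la\varphi,\dot A\varphi\ra=\sum\dot\lambda_k|c_k|^2+\la\varphi^\perp,\dot A\varphi^\perp\ra+O(K^2\beta).
\]
Lemma \ref{convex} gives $\dot\lambda_k\le\lambda_k-|y_k|^2/4$, and $\sum\lambda_k|c_k|^2=O(\beta)$. If $\|A\varphi^\perp\|\le\|\varphi^\perp\|/K$, we apply $\mathbf M(r,1/K)$. Otherwise $\|\varphi^\perp\|=O(K\beta)$. In both cases
\[
\la\varphi^\perp,\dot A\varphi^\perp\ra\le-\|\varphi^\perp\|^2/K+O(K\beta).
\]
Therefore $\la\varphi,\dot A\varphi\ra\le-\frac14r_1^2(1-p_{r_1}(\varphi))+O(K^2\beta)$. Finally, $K^2\beta\le2r_1^2/K$.
\end{proof}

For an $N$-chart, the lemma applies at every $x\in Q$ with $K=N$, $\epsilon=N^{1-a}$ and any $r_1\in[N^{-2\cdot10^4},N^{-1}]$.

\begin{Lemma}\label{wegner}
Consider an $N$-chart, and let $r_1\in\{N^{-2},N^{-1000}\}$ and $\gamma=r_1^9$. For all $x\in Q$ outside a set of measure $|Q|/N$,
\begin{equation}\label{gap}
\|\varphi\|=1,\quad\operatorname{supp}\varphi\subset[-5N,5N],\quad p_{r_1}(\varphi)\le\tfrac12\qquad\Longrightarrow\qquad\|A\varphi\|>\gamma .
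\end{equation}
\end{Lemma}

\begin{proof}
The set where \eqref{gap} fails is relatively closed. Cut $Q$ into cubes of diameter comparable to $T=r_1^2N^{-2}$. In one of them, let $\xi_0$ and $\dot A_0$ be the values of $\xi$ and $\dot A$ at the centre. Note that $|\xi_0|\ge c$, and that $\dot A=\dot A_0+O(T)$ on this cube.

Let $x_i=x+t_i\xi_0$ be points of this cube at which \eqref{gap} fails, with corresponding vectors $\varphi_i$. Suppose that $|t_i-t_j|\ge\gamma N^2r_1^{-2}$ for $i\ne j$. Lemma \ref{refine} gives $\la\varphi_i,\dot A_0\varphi_i\ra\le-r_1^2/20$. Moreover,
\[
A(x_i)-A(x_j)=(t_i-t_j)(\dot A_0+O(T)),\qquad|\la\varphi_i,(A(x_i)-A(x_j))\varphi_j\ra|\le2\gamma .
\]
So $|\la\varphi_i,\dot A_0\varphi_j\ra|\le Cr_1^2N^{-2}$ for $i\ne j$. For at most $10N+2$ points, the matrix $\la\varphi_i,\dot A_0\varphi_j\ra$ is therefore diagonally dominant, and the $\varphi_i$ are linearly independent. They lie in a space of dimension at most $10N+1$, so there are at most $10N+1$ points.

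Thus the bad set has length at most $C\gamma N^3r_1^{-2}$ on each line parallel to $\xi_0$. By Fubini's theorem, its relative measure is at most $C\gamma N^5r_1^{-4}\le CN^{-5}$.
\end{proof}

\subsection{Iterative Lemma}\label{iter}
Let $\alpha\notin\Q^d$. There are two kinds of scales.
\begin{itemize}
\item $N$ is \emph{nonresonant} if $\tn{k\alpha}>N^{-1000}$ for $0<|k|\le4N$. Put $Y=N$. A point $x\in Q$ is \emph{good} if \eqref{gap} holds with $r_1=N^{-1000}$.
\item Otherwise $N$ is \emph{Liouvillean}. Let $q\le4N$ be the least positive integer with $\delta:=\tn{q\alpha}\le N^{-1000}$. Write $q\alpha=p+\delta\omega$, with $p\in\Z^d$ and $|\omega|=1$. Put $Y=1/\delta$. A point $x\in Q$ is \emph{good} if \eqref{gap} holds with $r_1=N^{-2}$, and $|\partial_\omega E(x)|\ge1/N$.
\end{itemize}
We have $\partial_\omega^2E\ge\frac12$. Together with Lemma \ref{wegner}, this shows that in both cases the points which are not good have measure at most $N^{-1/2}|Q|$.

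The next scale is $N'=Y^B$, so that $R'=N'^{-\tau}=Y^{-10^4}$. We call a quantity \emph{negligible} if it is at most $Y^{-M/2+C_*}$, with $C_*$ independent of $M$. We fix $M$ so large that the finitely many negligible quantities below are at most $N'^{-a-1}$.

\begin{Proposition}[Iterative Lemma]\label{iterate}
Given an $N$-chart on $Q$, there are disjoint dyadic cubes $P\subset Q$ covering the good points, and on each $P$ a smooth function $E'$ with
\[
|E'-E|\le N^{-3}\operatorname{diam}P,\qquad|\nabla(E'-E)|\le N^{-3}.
\]
Every dyadic cube $Q'\subset P$ with diameter in $(R'/200,R'/100]$ carries an $N'$-chart whose energy on $Q'$ is $E'$.
\end{Proposition}

In both cases we first find $E'$ and $\psi'$ with negligible residual, but with $E'$ possibly not real at real points. Since $\hH(z)^*=\hH(\bar z)$, the quantity
\[
\big(E'(z)-\overline{E'(\bar z)}\big)\la\psi'(\bar z),\psi'(z)\ra
\]
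is then negligible. The scalar product will have modulus at least $\frac12$. So we may replace $E'(z)$ by $\frac12(E'(z)+\overline{E'(\bar z)})$. We call this \emph{symmetrizing}.

\subsection{The nonresonant step}
The cubes $P=Q'$ are those of the new size that contain a good point $x_0$. Truncate $W$ at range $N^\tau$; the change is negligible. Put $u=\psi(x_0)$, $A_0=\hH(x_0)-E(x_0)$, $J=[-N,N]$ and $\gamma=N^{-9000}$.

Among the copies with $\tn{k\alpha}\le N^{-1000}$, only $u$ meets $J$. So \eqref{gap} gives
\begin{equation}\label{gap0}
\|A_0\varphi\|+|\la u,\varphi\ra|\ge\tfrac34\gamma\|\varphi\|\qquad\text{if }\operatorname{supp}\varphi\subset J .
\end{equation}

\begin{Lemma}\label{cut1}
There are integers $c_-<-m$ and $c_+>m$ in $J$ with the following property. If $|z-x_0|$ and $|\lambda-E(x_0)|$ are at most $N^2R'$, then for all $\varphi$,
\[
\|[W,1_{\ge c_\pm}]\varphi\|\le4N\|1_J(\hH(z)-\lambda)\varphi\|+N^{-M}\|\varphi\| .
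\]
\end{Lemma}

\begin{proof}
Partition $\T^d$ into $CN^{1/10}$ cells of diameter $R/2$. Apply the pigeonhole principle to the points $k\alpha$, where $k\in[0,N/2]$ is a multiple of $\lceil10N^\tau\rceil$. We obtain positive such multiples $k_1<\dots<k_{2M+1}$ with $\tn{k_i\alpha}\le R/2$. Put
\[
\chi_i=1_{\ge c_0+k_i},\qquad t_i=\|[W,\chi_i]\varphi\|,\qquad b=\|1_J(\hH(z)-\lambda)\varphi\|,
\]
and $\varphi_i=(\chi_{i-1}-\chi_{i+1})\varphi$. By \eqref{cov}, (C4) and \eqref{local}, $t_i\le Nb+2N^{-a}\|\varphi_i\|$.

The vector $\varphi_i$ is supported in $(m,N]$, so it is orthogonal to $u$. By \eqref{gap0},
\[
\|\varphi_i\|\le2\gamma^{-1}\|(\hH(z)-\lambda)\varphi_i\|\le2\gamma^{-1}(b+t_{i-1}+t_{i+1}).
\]
Hence $t_i\le2Nb+N^{-1}\max(t_{i-1},t_{i+1})$. Iterate this $M$ times from $i=M+1$, and use $t_i\le\|\varphi\|$. This proves the claim for $c_+=c_0+k_{M+1}$. For $c_-$, use the integers $-k_i$.
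\end{proof}

By \eqref{gap0}, the adjoint of the map
\[
\ell^2(\Z)\oplus\C\to\ell^2(J),\qquad(f,\lambda)\mapsto1_J(A_0f-\lambda u),
\]
is bounded below. So this map has a right inverse of norm at most $2/\gamma$. For $|z-x_0|<3R'$ we solve
\begin{equation}\label{newton}
1_J(\hH(z)-E(z)-\lambda)(\psi(z)+f)=0
\end{equation}
with $(f,\lambda)$ in the range of this right inverse. The left side differs from the linear map above by three terms: a term of size $2N^{-a}$, a linear map of norm $CNR'\ll\gamma$, and $-\lambda1_Jf$. The contraction principle gives a solution which is holomorphic in $z$, with $\|f\|+|\lambda|\le N^{-9\cdot10^4}$.

Set $E'=E+\lambda$ and $\psi'=1_{[c_-,c_+)}(\psi+f)$. By \eqref{newton} and Lemma \ref{cut1}, $(\hH-E')\psi'$ is negligible. We symmetrize $E'$. By Cauchy's estimates, $E'-E$ is $O(N^{-6\cdot10^4})$ in $C^3$ on the new ball. Also $\psi'-\psi$ is $O(N^{1-9\cdot10^4})$ uniformly in $\theta$. This gives (C2), (C3) and the bounds in Proposition \ref{iterate}. Nonresonance gives (C1) with $m'=N$, and Lemma \ref{cut1} gives (C4).

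For (C5), let $x\in Q'$ and $r_1=R'/10$. Let $\varphi$ be a unit vector orthogonal to the new copies with $\tn{k\alpha}\le r_1$, such that $\|(\hH(x)-E'(x))\varphi\|\le1/N'$. The new copies have disjoint supports, and each is close to the corresponding old one. So $p_{r_1}(\varphi)\le\frac12$ for the old chart. Lemma \ref{refine} gives $\la\varphi,\dot A\varphi\ra\le-r_1^2/10$. Passing from $E$ to $E'$ changes $\dot A$ by $O(N^{-6\cdot10^4})\ll r_1^2$. Since $r_1^2\gg1/N'$, (C5) follows.

The Liouvillean step is carried out in Section \ref{liou}.

\subsection{Proof of Theorem \ref{tech}}
Start from the $N_0$-charts and iterate Proposition \ref{iterate}. The scales $N_n$ depend only on $N_0$ and $\alpha$.

For each cube $P$ of step $n$, choose a smooth cutoff $\chi_P$ supported inside $P$. We take it equal to $1$ outside a subset of $P$ of relative measure $1/N_n$, with $|\nabla\chi_P|\le CN_n/\operatorname{diam}P$. Put
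\[
\widetilde E=D+\sum_n\sum_P\chi_P(E'-E).
\]
The $n$-th term is $O(N_n^{-2})$ in $C^1$.

Let $\mathcal G$ be the set of points of $\mathcal X$ which, at every step, are good and satisfy $\chi_P=1$. Then $|\mathcal X\setminus\mathcal G|\le C\sum N_n^{-1/2}$. Let $E_n$ and $\psi_n$ be $E$ and $\psi/\|\psi\|$, taken from the $N_n$-chart containing $x$. For $N_0$ large, (i)--(iii) follow.

To prove (iv), write $N=N_n$ and $\varphi=S^k\psi_n(x+k\alpha)$. The bound $m$ is the same for all charts of a given scale, and we may assume $|k|\le2m$. If $|E_n(x+k\alpha)-E_n(x)|\ge N^{-a/2}$, then (iv) follows from (C2).

Otherwise $\|A\varphi\|\le2N^{-a/2}$. The vector $\varphi^\perp=\varphi-\la\psi_n(x),\varphi\ra\psi_n(x)$ is supported in $[-3m,3m]$. By (C1) it is orthogonal to all copies with $\tn{k'\alpha}\le R/10$. Since $x$ is good, \eqref{gap} gives $\|\varphi^\perp\|\le N^{-10}$. So $\varphi$ is uniformly close in $\theta$ to a constant multiple of $\psi_n(x)$. This is impossible by (C3), because the winding numbers of these two loops are $k$ and $0$. \qed

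\section{The Liouvillean step}\label{liou}

Put
\[
\hbar=\delta/q,\qquad\rho=N^{-60},\qquad\epsilon_1=N^{-500},\qquad s=\delta^{1/20}.
\]
Thus $\alpha=p/q+\hbar\omega$, $\epsilon_1\ge\delta^{1/2}$ and $s\le N^{-50}$. By (C1), $q>4m$. By the minimality of $q$, $kp/q\in\Z^d$ only if $q\mid k$. Hence, for $|k|\le1/(2\delta)$,
\begin{equation}\label{arith}
\tn{k\alpha}\ge\frac1{2q}\ \text{ if }q\nmid k,\qquad k\alpha\equiv j\delta\omega\ \text{ and }\ \tn{k\alpha}=|j|\delta\ \text{ if }k=jq .
\end{equation}
The cubes $P$ are the dyadic cubes with diameter in $(\rho/200,\rho/100]$ that contain a good point $x_0$. We truncate $W$ at range $1/s$; the change is negligible.

\subsection{The periodic approximant}
Let $\hH^0$ be the dual operator with frequency $p/q$. Put
\[
u=\psi(x_0),\qquad\zeta=\partial_\omega E(x_0),\qquad A^0=\hH^0(x_0)-E(x_0),\qquad u'=\partial_\omega\hH^0(x_0)u .
\]
Then $1/N\le|\zeta|\le1$. Define
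\[
[f,g](\theta)=\frac1q\sum_{j\bmod q}\overline{f(\theta+j/q)}\,g(\theta+j/q).
\]
If $f$ and $g$ are supported in $[-m,m]$, this is the constant $\la f,g\ra$, because $2m<q$. Therefore $\Pi\varphi=\|u\|^{-2}u\,[u,\varphi]$ is the orthogonal projection onto the closed span of the vectors $S^{jq}u$.

Differentiate the residual in (C2) and pair it with $\psi(x)$. For real $x$ near $x_0$ this gives
\begin{equation}\label{HF}
\la\psi(x),\partial_\omega\hH(x)\psi(x)\ra=\|\psi(x)\|^2\partial_\omega E(x)+O(N^{2-a}).
\end{equation}
On vectors supported in $[-m,m]$, replacing $\alpha$ by $p/q$ costs $O(m\hbar)$. It follows that
\begin{equation}\label{basic}
\sup_\theta|A^0u|\le N^{-990},\qquad\|A^0\Pi\|\le N^{-990},\qquad[u,u']=\zeta\|u\|^2+O(N^{-990}).
\end{equation}

\begin{Lemma}\label{pergap}
If $\Pi\varphi=0$, then $\|\varphi\|\le N^{20}\|A^0\varphi\|$.
\end{Lemma}

\begin{proof}
Here we may truncate $W$ at range $N^\tau$, at a cost $N^{-2M}$. By \eqref{arith}, the copies at $x_0$ with $\tn{k\alpha}\le N^{-2}$ that meet $[-5N,5N]$ have $q\mid k$. Each of them is within $N^{-990}$ of $S^ku$. So \eqref{gap} gives
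\begin{equation}\label{locgap}
\|A^0f\|\ge\tfrac12N^{-18}\|f\|\qquad\text{if }\Pi f=0\text{ and }\operatorname{supp}f\subset[-5N,5N].
\end{equation}

Let $q'\le4N$ be the least multiple of $q$ which is at least $10N^\tau$. Put $\chi_i=1_{\ge c_0+iq'}$ and $\varphi_i=(\chi_i-\chi_{i+1})\varphi$. The operators $A^0$ and $\Pi$ commute with $S^q$. Using (C4) and \eqref{local} for each translate, and summing squares, we get
\[
\Big(\sum_i\|A^0\varphi_i\|^2\Big)^{1/2}\le CN\|A^0\varphi\|+CN^{-990}\|\varphi\| .
\]
After translation, \eqref{locgap} applies to $(1-\Pi)\varphi_i$. The supports of these vectors overlap with multiplicity at most three, and their sum is $\varphi$. Using \eqref{basic}, we conclude that $\|\varphi\|\le CN^{19}\|A^0\varphi\|+N^{-900}\|\varphi\|$.
\end{proof}

Let $\mathcal S=\{k:|k|\le\rho/\hbar\}$. Suppose that $|x-x_0|$ and $|\lambda-E(x_0)|$ are at most $\rho$. On vectors supported in $\mathcal S$ we then have $\hH(x)-\lambda=A^0+O(\rho)$. So for such vectors
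\begin{equation}\label{star}
\|(1-\Pi)\varphi\|\le N^{20}\|(\hH(x)-\lambda)\varphi\|+N^{-39}\|\varphi\| .
\end{equation}

\subsection{The new Bloch wave}

\begin{Proposition}\label{wkb}
There are functions $\sigma(z,\theta)$, $f(z,\theta)$ and $\lambda(z)$, holomorphic and bounded by $\epsilon_1$ for $|z-x_0|<\rho$ and $|\Im\theta|<s/3$, with the following properties. In the variable $\theta$, $f$ is $1$-periodic, and $\sigma$ is $1/q$-periodic with mean zero. Let $\Sigma$ be the primitive of $\sigma$ with mean zero, and put
\[
E'=E+\lambda,\qquad\Phi=\e(\Sigma/\hbar)(\psi+f).
\]
Then $\e(-\Sigma/\hbar)(\hH-E')\Phi$ is negligible, uniformly for real $\theta$.
\end{Proposition}

The proof is in the Appendix. The phase $\Sigma/\hbar$ may be enormous. The next lemma shows that it is nevertheless almost real.

\begin{Lemma}\label{flux}
For real $z=x$ and real $\theta$, the function $\mathcal M=|\e(\Sigma/\hbar)|^2$ equals $1+O(N\epsilon_1)$.
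\end{Lemma}

\begin{proof}
Since $\frac12\le|\psi+f|\le2$, pairing the equation with $\Phi$ shows that $\Im E'$ is negligible. Let
\[
J_j(\theta)=\Im\big(\e(x_j)\,[\Phi,\Phi(\cdot+\alpha_j)](\theta)\big),
\]
which is $1/q$-periodic. By \eqref{dual},
\[
\sum_j\big(J_j(\theta)-J_j(\theta-\hbar\omega_j)\big)=-8\pi^2\,\Im[\Phi,\hH\Phi](\theta).
\]
The right side is a negligible multiple of $\max\mathcal M$. The left side is the derivative of
\[
\mathcal I(\theta)=\sum_j\int_{\theta-\hbar\omega_j}^\theta J_j .
\]

The function $\Sigma$ is $1/q$-periodic, and $\Sigma/\hbar$ changes by $O(\epsilon_1)$ over a distance $\hbar$. Hence
\[
J_j=\mathcal M\Big(\sum_k|\hat\psi(k)|^2\sin2\pi(x_j+k\alpha_j)+O(\epsilon_1)\Big).
\]
By \eqref{HF},
\[
\mathcal I=\hbar\,\mathcal M\big(2\pi\|\psi\|^2\partial_\omega E(x)+O(\epsilon_1)\big).
\]
Here $|\partial_\omega E(x)|\ge1/(2N)$. Since $\mathcal I$ is almost constant, we obtain $\mathcal M=(1+O(N\epsilon_1))\max\mathcal M$. Finally, $\log\mathcal M$ has mean zero.
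\end{proof}

Let $\mathcal U$ be the complex $\delta^2$-neighbourhood of the real ball $\{|x-x_0|\le\rho/2\}$. Since $|\nabla_z\Sigma|\le C\epsilon_1/\rho$, we have $|\Phi|\le2$ and $|\nabla_z\Phi|\le1/\delta$ for $z\in\mathcal U$ and real $\theta$. Also $|\Phi|\le C\exp(2\pi\epsilon_1|\Im\theta|/\hbar)$ for $|\Im\theta|\le s/4$. Therefore
\[
|\widehat\Phi(k)|\le C\exp\big(-\tfrac\pi2s(|k|-\epsilon_1/\hbar)\big).
\]
Let $m'=\lfloor2\epsilon_1/\hbar\rfloor$ and $\psi'=1_{[-m',m']}\Phi$. Since $s\epsilon_1/\hbar\ge\delta^{-2/5}$, the difference $\Phi-\psi'$ is uniformly negligible. So $(\hH-E')\psi'$ is negligible on $\mathcal U$. We symmetrize $E'$.

By Cauchy's estimates, $E'-E=O(N^{-320})$ in $C^3$ on the ball of radius $\rho/2$. The factor $\e(\Sigma/\hbar)$ has winding number zero. Together with Lemma \ref{flux}, this gives (C2), (C3) and the bounds in Proposition \ref{iterate}. Since $4m'\le1/(2\delta)$, (C1) follows from \eqref{arith}.

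\subsection{Decay and completeness}
In this subsection $x$ is real, $|x-x_0|\le\rho/2$, and $c_1=\lfloor\rho/(2\hbar)\rfloor$.

\begin{Lemma}\label{cut2}
If $(z,\lambda)$ is within $N^{-64}$ of $(x,E(x))$, then for all $\varphi$,
\[
\|[W,1_{\ge\pm c_1}]\varphi\|\le N^{64}\|1_{\mathcal S}(\hH(z)-\lambda)\varphi\|+\delta^{M/2}\|1_{\mathcal S}\varphi\| .
\]
\end{Lemma}

\begin{proof}
Let $\mathcal Z=\{k\in\mathcal S:|k|\ge\rho/(10\hbar)\}$, and let $g$ be supported in $\mathcal Z$. An old copy $\psi_{jq}=S^{jq}\psi(x+j\delta\omega)$ meets $\mathcal Z$ only if $\rho/11\le|j|\delta\le2\rho$. For such $j$ we have $|E(x+j\delta\omega)-E(x)|\ge\rho/(22N)$. So, with $A=\hH(x)-E(x)$, (C2) gives
\[
\Big(\sum_j|\la\psi_{jq},g\ra|^2\Big)^{1/2}\le CN\rho^{-1}\big(\|Ag\|+N^{-990}\|g\|\big).
\]
These copies are within $CN\rho$ of $S^{jq}u$. Hence $\|\Pi g\|\le CN^{61}\|Ag\|+CN\rho\|g\|$. With \eqref{star} we get $\|g\|\le N^{62}\|Ag\|$, and therefore
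\[
\|g\|\le2N^{62}\|(\hH(z)-\lambda)g\| .
\]

Choose cutoffs $0\le\chi_0,\dots,\chi_M\le1$ supported in $\mathcal Z$, with Lipschitz constants at most $CM\hbar/\rho$. We take $\chi_0=1$ within distance $1/s$ of $\pm c_1$, and $\chi_{i+1}=1$ within distance $1/s$ of $\operatorname{supp}\chi_i$. Then $\|[W,\chi_i]\varphi\|\le CM\hbar\rho^{-1}\|\chi_{i+1}\varphi\|$. Taking $g=\chi_i\varphi$, we find
\[
\|\chi_i\varphi\|\le2N^{62}\|1_{\mathcal S}(\hH(z)-\lambda)\varphi\|+\delta^{1/2}\|\chi_{i+1}\varphi\| .
\]
Iterate, and note that $\|[W,1_{\ge\pm c_1}]\varphi\|\le\|\chi_0\varphi\|$.
\end{proof}

This proves (C4). The energies of the new copies $S^{jq}\psi'(x+j\delta\omega)$ form a ladder of step close to $\delta\zeta$. The next lemma shows that there are no other states between the rungs.

\begin{Lemma}\label{ladder}
Let $\lambda$ be real with $|\lambda-E'(x)|\le\frac23\delta|\zeta|$, and let $A_\lambda=\hH(x)-\lambda$. If $\varphi\perp\psi'(x)$, then
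\[
\|1_{[-c_1,c_1)}\varphi\|\le\delta^{-3}\|1_{\mathcal S}A_\lambda\varphi\|+\delta^{M/2-3}\|1_{\mathcal S}\varphi\| .
\]
\end{Lemma}

\begin{proof}
The vector $g=1_{[-c_1,c_1)}\varphi$ is orthogonal to $\psi'=\psi'(x)$, since $m'<c_1$. By Lemma \ref{cut2}, it is enough to prove $\|g\|\le\delta^{-2}\|A_\lambda g\|$.

Let $\Theta=\e(\Sigma/\hbar)/|\e(\Sigma/\hbar)|$, which is unimodular and $1/q$-periodic. By Proposition \ref{wkb} and Lemma \ref{flux}, uniformly in $\theta$,
\begin{equation}\label{shape}
\psi'=\Theta u+O(N^{-50}),\qquad\psi'(\cdot\pm\alpha_i)=\Theta\,u(\cdot\pm p_i/q)+O(N^{-50}).
\end{equation}
For a bounded function $h$, the numbers $\la S^{jq}h,g\ra$ are the Fourier coefficients of $[h,g]$. Their $\ell^2$ norm is at most $\sup|h|\,\|g\|$.

Put $b_j=\la S^{jq}\psi',g\ra$. Then $b_0=0$, and $b_j=0$ for $|j|\delta>2\rho$. By \eqref{shape},
\begin{equation}\label{bnorm}
\|b\|_{\ell^2}=\|u\|\,\|\Pi g\|+O(N^{-50})\|g\| .
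\end{equation}
For $0<|j|\delta\le2\rho$, \eqref{cov} gives, up to a negligible multiple of $\|g\|$,
\[
\la S^{jq}\psi',A_\lambda g\ra=(E'(x)-\lambda)b_j+j\delta\,d_j,
\]
where
\[
d_j=\Big\la S^{jq}\,\frac{\hH(x+j\delta\omega)-\hH(x)}{j\delta}\,\psi',\ g\Big\ra .
\]

By \eqref{dual}, the difference quotient is a combination of the $2d$ translations by $\pm\alpha_i$. Its coefficients are within $O(\rho)$ of those of $\partial_\omega\hH^0(x_0)$. By \eqref{shape}, the $d_j$ therefore agree with the Fourier coefficients of $\overline\Theta[u',g]$, up to $O(N^{-50})\|g\|$ in $\ell^2$. By \eqref{basic}, we have in $L^2$
\[
[u',g]=\zeta[u,g]+O\big(\|(1-\Pi)g\|+N^{-990}\|g\|\big).
\]
Using \eqref{star}, we conclude that
\[
\|(d_j-\zeta b_j)_j\|_{\ell^2}\le CN^{20}\|A_\lambda g\|+CN^{-39}\|g\| .
\]
For $j\ne0$ we have $|E'(x)-\lambda+j\delta\zeta|\ge|j|\delta/(3N)$. Dividing by this quantity gives
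\[
\|b\|_{\ell^2}\le C(N\delta^{-1}+N^{21})\|A_\lambda g\|+CN^{-38}\|g\| .
\]
Together with \eqref{bnorm} and \eqref{star}, this proves the claim.
\end{proof}

\subsection{End of the proof of Proposition \ref{iterate}}
It remains to prove (C5). Fix $x\in P$. We first show that $(E',\psi')$ satisfies $\mathbf M(N^{-65},\delta^4)$ at $x$. Let $\varphi$ be a unit vector which is orthogonal to the new copies with $\tn{k\alpha}\le N^{-65}$, and which satisfies $\|(\hH(x)-E'(x))\varphi\|\le\delta^4$.

Call $k$ a \emph{centre} if
\[
\tn{k\alpha}\le N^{-65}\qquad\text{and}\qquad|E'(x+y_k)-E'(x)|\le\tfrac23\delta|\zeta| .
\]
We have $\partial_\omega E'=\zeta+O(\rho)$. So by \eqref{arith}, two distinct centres within distance $1/(2\delta)$ differ by $\pm q$. Hence the intervals $k+\mathcal S$, with $k$ a centre, overlap with multiplicity at most two. Apply Lemma \ref{ladder} at $x+y_k$ to $S^{-k}\varphi$, with $\lambda=E'(x)$, and sum the squares:
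\begin{equation}\label{mass}
\sum_{k\text{ centre}}\|1_{k+[-c_1,c_1)}\varphi\|^2\le C\delta^2 .
\end{equation}

Let $r_1=N^{-70}$ and $\tn{k\alpha}\le r_1$. The sequence $j\mapsto E'(x+y_k+j\delta\omega)$ starts within $r_1$ of $E'(x)$, and its steps are $\delta\zeta(1+o(1))$. So $k+jq$ is a centre for some $j$ with $|j|\delta\le3Nr_1$. The old copy $\psi_k$ is then supported in $k+jq+[-c_1,c_1)$. The old copies have disjoint supports, so \eqref{mass} gives $p_{r_1}(\varphi)\le\frac12$ for the old chart.

Moreover, $\|(\hH(x)-E(x))\varphi\|\le\delta^4+\epsilon_1\le r_1^2N^{-3}$. By Lemma \ref{refine}, $\la\varphi,\dot A\varphi\ra\le-N^{-140}/10$. Passing from $E$ to $E'$ changes $\dot A$ by $O(N^{-320})$. This proves $\mathbf M(N^{-65},\delta^4)$. The argument is unaffected by the negligible truncation of $W$.

Next, consider two distinct new copies with $\tn{k\alpha},\tn{k'\alpha}\le N^{-65}$ whose supports overlap. By \eqref{arith}, $k-k'=jq$ and $y_k-y_{k'}=j\delta\omega$. Their energies therefore differ by at least $\delta/(2N)$, so their scalar product is negligible.

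Thus Lemma \ref{refine} applies to $(E',\psi')$, with $K=\delta^{-4}$, $r=N^{-65}$, $r_1=R'/10$ and $\epsilon$ negligible. Since $r_1^2K^{-3}\ge1/N'$, it gives (C5) on every $Q'\subset P$. \qed

\section{Appendix: Proof of Proposition \ref{wkb}}

For a function $g$ and a complex number $\theta$, put $|g|_\theta^2=\frac1q\sum_j|g(\theta+j/q)|^2$. Extend $[u,g]$ holomorphically in $\theta$. For $0<t\le s$, we use two Banach spaces.
\begin{itemize}
\item $\mathcal Y_t$ consists of the bounded holomorphic $1$-periodic functions on $|\Im\theta|<t$, with norm $\sup_\theta|g|_\theta$.
\item $\mathcal X_t$ consists of the triples $X=(\sigma,f,\lambda)\in\mathcal Y_t\times\mathcal Y_t\times\C$ such that $\sigma$ is $1/q$-periodic with mean zero, and $[u,f]=0$.
\end{itemize}
The truncated $w$ and its derivative are bounded on these strips, and $ms\ll1$.

Write $h=\psi(z)+f$. By \eqref{dual}, the quantity to be made negligible is
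\begin{multline*}
\mathcal F_\hbar(X)=\Big(w+\frac d{4\pi^2}-E(z)-\lambda\Big)h\\
-\frac1{8\pi^2}\sum_{j,\pm}\e\Big(\pm z_j\pm\omega_j\int_0^1\sigma(\theta\pm t\hbar\omega_j)\,dt\Big)\,h\Big(\theta\pm\frac{p_j}q\pm\hbar\omega_j\Big).
\end{multline*}
Setting $\hbar=0$ in this formula gives
\[
\mathcal F_0(X)=(\hH^0(z+\sigma(\theta)\omega)-E(z)-\lambda)h .
\]
This is a holomorphic map $\mathcal X_t\to\mathcal Y_t$, with bounded second derivative near zero. Its derivative at zero is within $O(N\rho)$ of
\[
\mathcal L(\sigma,f,\lambda)=A^0f+\sigma u'-\lambda u .
\]

\emph{Inverting $\mathcal L$.} The operator $A^0$ acts on each fibre $\theta+\Z/q$ by a $q\times q$ matrix, which is Hermitian for real $\theta$. By continuity in $\theta$, Lemma \ref{pergap} holds on every real fibre. On such a fibre, consider the square linear system
\[
A^0f+\sigma u'=g,\qquad[u,f]=\beta
\]
in the unknowns $(\sigma,f)$. Subtracting a multiple of $u$ from $f$, we reduce to $\beta=0$. Pairing with $u$ and using \eqref{basic} gives $|\sigma|\le CN(|g|_\theta+N^{-990}|f|_\theta)$. Lemma \ref{pergap} gives $|f|_\theta\le N^{20}(|g|_\theta+C|\sigma|)$. So the system has an inverse of norm at most $CN^{21}$.

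For $|\Im\theta|<s$ the matrix of the system changes by $O(Ns)$, so the same bound holds. The solution is holomorphic in $\theta$. By uniqueness, $\sigma$ is $1/q$-periodic, and the fibrewise solutions $f$ define one function.

For $g=u$, \eqref{basic} shows that $\sigma=(1+o(1))/\zeta$ at real $\theta$, so its mean has modulus at least $\frac12$. Hence for every $g$ there is exactly one $\lambda$ for which the solution with right side $g+\lambda u$ has $\sigma$ of mean zero. Thus $\mathcal L$ is invertible, and $\|\mathcal L^{-1}\|\le N^{45}$.

\emph{Solving $\mathcal F_0(X)=g$.} By (C2), as in \eqref{basic}, $\|\mathcal F_0(0)\|\le N^{-990}$. Apply the contraction principle in the ball of radius $N^{-50}$ of $\mathcal X_t$. For $\|g\|\le N^{-900}$, it gives a unique solution of $\mathcal F_0(X)=g$ in this ball. The solution has norm at most $N^{-800}$. It is $N^{46}$-Lipschitz in $g$, and holomorphic in $z$ if $g$ is.

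\emph{Iteration.} Let $t_i=s(1-i/(2M))$ and $X_0=0$. For $0\le i<M$, define $X_{i+1}\in\mathcal X_{t_{i+1}}$ by
\[
\mathcal F_0(X_{i+1})=(\mathcal F_0-\mathcal F_\hbar)(X_i).
\]
Consider $\mathcal F_0-\mathcal F_\hbar$ as a map from the unit ball of $\mathcal X_{t_i}$ to $\mathcal Y_{t_{i+1}}$. By Cauchy's estimates, its size and its Lipschitz constant are at most $CM\hbar/s\le\delta^{0.94}\le N^{-900}$. So the $X_i$ are well defined, and $\|X_{i+1}-X_i\|\le\delta^{0.89i}$ on the strip of width $t_{i+1}$. Consequently
\[
\mathcal F_\hbar(X_M)=(\mathcal F_\hbar-\mathcal F_0)(X_M)-(\mathcal F_\hbar-\mathcal F_0)(X_{M-1})
\]
is $O(\delta^{M/2})$ for $|\Im\theta|<s/3$. Passing from $|\cdot|_\theta$ to pointwise bounds costs a factor $\sqrt q\le N$. So $X_M$ has the required properties. \qed

\end{document}
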